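# Koszul duality between Higgs and Coulomb categories $\mathcal O$ for arbitrary gauge theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Webster proved Koszul duality between the categories $\mathcal O$ of the Higgs and Coulomb branches of a pair $(G,V)$ for smooth hypertoric varieties and for quiver varieties of finite type and affine type A. His general statement depends on a hypothesis $(\dagger')$ about equivariant D-modules. We prove this hypothesis for every connected reductive group $G$ and every representation $V$. We deduce that, for all sufficiently deep flavors, the Koszul dual of the Coulomb category is a direct factor of the Higgs category. It is the whole Higgs category whenever $G$ acts freely on the semistable locus, and for every quiver with every stability condition.

## 1. Introduction

### 1.1 Previous results

Let $G$ be a connected complex reductive group and $V$ a representation. Webster [W, Theorem A] compares the Koszul dual of category $\mathcal O$ for the Coulomb branch [BFN] with category $\mathcal O$ for the Higgs branch. The comparison uses explicit pushforward D-modules $L_\gamma$ on $V$ and two hypotheses [W, §2.11].

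- Hypothesis $(\dagger')$ says that a simple module in the Higgs category which is not Ext-orthogonal to the $L_\gamma$ is a summand of one of them, and of an "unsteady" one if it is unstable. It is used to prove that the comparison functor is fully faithful onto a block.
- Hypothesis $(\dagger)$ requires that every simple module be such a summand. It is used to prove that the functor is an equivalence.

Webster establishes $(\dagger')$ for abelian $G$. He establishes $(\dagger)$ for smooth hypertoric varieties (see also [BLPW1]) and for quivers of type ADE and affine type A [W2]. He expects the equivalence for all smooth Higgs branches.

For other quivers, the argument of [W2] rests on an unpublished theorem of Baranovsky and Ginzburg. The case of loop-free quivers with trivial flavor is a conjecture of Lusztig. Hennecart [He] proved it for affine quivers, and Fang [Fa] has announced a proof for all loop-free quivers. I know of no previous result for general $(G,V)$.

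### 1.2 Setup

Fix a maximal torus $T\subset G$ with Weyl group $W$. Let $D$ be the ring of differential operators on $V$ and $\mu:T^*V\to\mathfrak g^*$ the moment map. A *module* is a strongly $G$-equivariant $D$-module, and $SS$ denotes the characteristic variety.

For a character $\chi$, a point of $T^*V$ is *$\chi$-unstable* if every function of weight $k\chi$, $k>0$, vanishes at it. Equivalently, the point has a limit under a one-parameter subgroup $\beta$ with $\langle\chi,\beta\rangle>0$. A coherent module is $\chi$-unstable if its characteristic variety is.

Fix a character $\xi$ of $G$ and a rational cocharacter $\psi$ of $GL(V)$ commuting with $G$. Put
$$\tilde G=G\times\mathbb C^*,\qquad Q=\tilde G\times\mathbb C^*.$$
The first $\mathbb C^*$ acts on $V$ through a positive integral multiple of $\psi$, and the second acts by scalars. Let $\nu$ and $\varepsilon$ be the projections to these two factors. We regard $\psi$ as a cocharacter of the first factor with $\langle\nu,\psi\rangle>0$. Cocharacters are always rational and lie in the evident maximal torus.

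A cocharacter $\gamma$ of $Q$ determines a parabolic $P_\gamma\subset G$, a Levi subgroup $G_\gamma$, and subspaces $V^\gamma$, $V_{\gamma>0}$, $V_{\gamma\ge0}$. Call $\gamma$ *generic* if $V^\gamma=0$. In that case let $L_\gamma$ be the D-module pushforward of the constant sheaf along
$$G\times^{P_\gamma}V_{\gamma>0}\longrightarrow V .$$
It is a sum of shifts of simple modules, and is self-dual up to shift. "Summand" will mean summand up to shift. Put
$$R_\gamma=\{\beta\in\mathfrak t_{\mathbb R}:\ \alpha(\beta)\alpha(\gamma)\ge0\text{ for all roots and all weights }\alpha\text{ of }V\}.$$
Call $\gamma$ *unsteady* if $\xi$ is positive somewhere on $R_\gamma$. This implies unsteadiness in the sense of [W].

Let $\Gamma_\psi$ be the set of generic points of $\psi+\mathfrak t_{\mathbb Q}$. We assume $\Gamma_\psi\neq\emptyset$.

Every flavor $\phi$ in the sense of [W] gives such a $\psi$. Indeed, let the integral lifts of $\phi$ act on $V$ by Webster's weights $\varphi_i^{\rm mid}=\varphi_i+\frac12$. They form a $W$-stable coset $\Gamma_\phi\subset\Gamma_\psi$ of the cocharacter lattice of $T$.

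Call $\phi$ *saturated* if every chamber of the weight hyperplanes in $\psi+\mathfrak t_{\mathbb Q}$ meets $\Gamma_\phi$. Replacing $\psi$ by a suitable large odd multiple makes $\phi$ saturated and does not change the Higgs category defined next.

**The Higgs category.** Let $\mathcal N_\psi\subset T^*V$ consist of the points $x$ such that $\psi(t)x\to0$ in $T^*V/\!\!/G$ as $t\to0$. Let $p\mathcal O$ be the category of coherent modules with $SS\subset\mathcal N_\psi$ on which the vector field of $\psi$ acts locally finitely. Let $\mathcal H$ be the quotient of $D^b_{\rm coh}(V/G)$ by the complexes with $\xi$-unstable cohomology. Then $\mathcal O_H$ is the image of $p\mathcal O$ in the heart of $\mathcal H$.

Local finiteness is the usual regularity condition [BLPW2, W2]. The support condition in [W] is stronger than ours, so Theorems 1 and 3 apply to it as well. Our quotient is that of McGerty and Nevins [MN]. It agrees with the quotient in [W] when the action on $\mu^{-1}(0)^{ss}$ is free.

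**The Coulomb category.** Consider integral weight modules over the quantized Coulomb branch with the reflected flavor $\phi^\circ$ of [W]. After the same reflection, their weights are indexed by $\Gamma_\phi$. Let $\mathcal O_C$ consist of those on whose weights $\xi$ is bounded above. If every semistable point of $\mu^{-1}(0)$ is stable, this is Webster's category $\mathcal O$ (Remark 5.3).

We will see that $\mathcal O_C$ is the category of finite-dimensional nilpotent modules over a non-negatively graded algebra with semisimple degree-zero part. As in [W], $\mathcal O_C^!$ is the corresponding category for the quadratic dual algebra.

### 1.3 Results

**Theorem 1.** *For all $(G,V,\psi)$, each simple object $M$ of $p\mathcal O$ satisfies exactly one of the following.*

- *(a) $M$ is a summand of $L_\gamma$ for some $\gamma\in\Gamma_\psi$.*
- *(b) $\operatorname{Ext}^\bullet(L_\gamma,M)=\operatorname{Ext}^\bullet(M,L_\gamma)=0$ for every generic $\gamma$.*

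*In case (a), if $M$ is $\xi$-unstable then $\gamma$ can be chosen unsteady. Thus $(\dagger')$ always holds.*

Hence the simples of type (a) generate a direct factor $\mathcal O_H^{\rm pr}$ of $\mathcal O_H$, the *principal block*.

**Theorem 2.** *Suppose no nontrivial central subtorus of $G$ acts trivially on $V$. For every $\phi$ and $\xi$ there is an exact fully faithful functor $\mathcal O_C^!\to\mathcal O_H$, compatible with graded lifts. Its image is the Serre subcategory generated by the summands of the $L_\gamma$, $\gamma\in\Gamma_\phi$. If $\phi$ is saturated, the image is $\mathcal O_H^{\rm pr}$.*

**Theorem 3.** *We have $\mathcal O_H^{\rm pr}=\mathcal O_H$ in each of the following cases.*

- *(i) $G$ acts freely on $\mu^{-1}(0)^{ss}$.*
- *(ii) $(G,V)$ comes from any quiver, with loops and framing allowed, and $\xi$ is arbitrary. Here every simple object of $p\mathcal O$ is of type (a).*

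*In both cases the functor of Theorem 2 is an equivalence $\mathcal O_C^!\simeq\mathcal O_H$ for saturated $\phi$.*

Some hypothesis is needed in Theorem 3. For $\mathbb C^*$ acting on $\mathbb C$ with weight $2$, the module $x^{1/2}\mathbb C[x^{\pm1}]$ is of type (b) and is never unstable.

The loop-free case of (ii) with $\psi$ trivial is Lusztig's conjecture, for which I claim no priority. I do not classify the simples of type (b). For non-saturated $\phi$, I describe the image in Theorem 2 by its simple objects and not by a support condition.

Section 3 shows that unstable modules are induced. It adapts the zonotope argument of Špenko and Van den Bergh [ŠV], in the spirit of Vogan's minimal $K$-types; compare also [MN]. Section 4 shows that a nilpotent simple module which is semistable for two opposite characters has vanishing restrictions. That argument is modelled on Fernando's treatment of weight modules [Fe]. Gauging the scalars guarantees that a suitable character exists, even when $G$ is semisimple.

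## 2. Induction and restriction

Sections 2 and 3 hold for any connected reductive group and representation. We will apply them to $G$, $\tilde G$, $Q$ and their Levi subgroups.

Let $\mathcal D(V/G)$ be the unbounded derived category of D-modules on the stack [DG]. Taking the underlying representation is a conservative t-exact functor to $D(\operatorname{Rep}G)$.

Let $\beta$ be a cocharacter of $G$, or of the product of $G$ with a torus acting on $V$ and commuting with $G$. The diagram
$$V^\beta/G_\beta\xleftarrow{\ q\ }V_{\beta\ge0}/P_\beta\xrightarrow{\ p\ }V/G$$
defines $\operatorname{Ind}_\beta=p_*q^*$, with right adjoint $\operatorname{Res}_\beta=q_*p^!$. On holonomic complexes there is also a left adjoint $\operatorname{Res}^*_\beta$, an even shift of $q_!p^*$. These functors depend only on the signs of the roots and weights at $\beta$.

A prime will denote objects attached to $(G_\beta,V^\beta)$. We have $L_\gamma=\operatorname{Ind}_\gamma\mathbb C$. Base change and the standard estimate for proper direct images give, for $N$ coherent,
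$$\operatorname{Ind}_\beta L'_\gamma=L_{\gamma+n\beta}\quad(n\gg0),\qquad SS(\operatorname{Ind}_\beta N)\subset G\cdot(T^*V)_{\beta\ge0}.\tag{2.1}$$
In particular $L_\gamma$ has cohomology in $p\mathcal O$ for $\gamma\in\Gamma_\psi$. If $\beta\in R_\gamma$, then $L_\gamma$ is a summand of $L_{\gamma+n\beta}$, because the subspace is unchanged and the parabolic shrinks. So an unsteady $L_\gamma$ is $\xi$-unstable.

**Lemma 2.1 (Mackey formula).** *Both $\operatorname{Res}_\beta L_\gamma$ and $\operatorname{Res}^*_\beta L_\gamma$ are direct sums of even shifts of the $L'_{w\gamma}$, for $w\in W_\beta\backslash W/W_\gamma$.*

*Proof.* By the Bruhat decomposition, the fiber product of $V_{\beta\ge0}/P_\beta$ and $V_{\gamma>0}/P_\gamma$ over $V/G$ has strata
$$(V_{\beta\ge0}\cap V_{w\gamma>0})/(P_\beta\cap P_{w\gamma}).$$
Such a stratum maps to $(V^\beta)_{w\gamma>0}/(G_\beta\cap P_{w\gamma})$, with fibers that are vector spaces modulo unipotent groups. By base change, both complexes are iterated extensions of even shifts of the $L'_{w\gamma}$. Taking $\beta$ generic shows that all odd Ext groups between the $L_\gamma$ vanish. Applied to the Levi, this splits the extensions. ∎

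We also need an algebraic description. Let $\mathsf E\subset D$ be the span of the coordinates $x_i$ and the derivatives $\partial_i$. Let $\mathsf E_\pm$ be its parts of positive and negative $\beta$-weight. The space $\mathsf E_+$ is spanned by the equations of $V_{\beta\ge0}$ and the derivatives along $V_{\beta>0}$, and these commute. The Koszul complex
$$K_\beta(M)=M\otimes\textstyle\bigwedge^\bullet\mathsf E_+^*$$
computes $\operatorname{Res}_\beta M$, up to a shift and a twist by a character.

Let $M_+\to M$ be the local cohomology of $M$ with respect to $\mathsf E_+$. It is a morphism in $\mathcal D(V/P_\beta)$. Kashiwara's lemma, after a partial Fourier transform, gives
$$K_\beta(M_+)\simeq K_\beta(M),\qquad H^j(M_+)=\operatorname{Sym}(\mathsf E_-)\otimes H^jK_\beta(M).\tag{2.2}$$
Up to shift and twist, $\operatorname{Ind}_\beta N$ is the direct image of $\operatorname{Sym}(\mathsf E_-)\otimes N$ along $V/P_\beta\to V/G$. The counit $\operatorname{Ind}_\beta\operatorname{Res}_\beta M\to M$ is adjoint to $M_+\to M$.

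**Lemma 2.2.** *Let $\beta$ be a cocharacter of $G$, and let $\varphi_i$ be the weights of $V$.*

- *(a) $\beta$ acts on $H^\bullet K_\beta(M)$ with the single weight $c(\beta)=\sum_{\varphi_i(\beta)<0}\varphi_i(\beta)$.*
- *(b) In $D(\operatorname{Rep}P_\beta)$, the projection $K_\beta(M)\to M$ factors through the counit.*
- *(c) If $M$ is a coherent module, then $\operatorname{Res}_\beta M$ has coherent cohomology, with characteristic variety in $SS(M)\cap T^*V^\beta$.*

*Proof.* (a) On the strongly equivariant module $H^j(M_+)$, the element $\beta$ acts by $-\sum\varphi_i(\beta)x_i\partial_i$. This is congruent to $c(\beta)$ modulo $D\mathsf E_+$.

(b) By (2.2) the projection factors through $M_+\to M$. By adjunction, that map factors through the counit.

(c) Filter $K_\beta(M)$ using a $G$-stable good filtration of $M$. The cohomology of the associated graded complex is coherent on $Y=(T^*V)_{\beta\ge0}$ and is supported on $SS(M)\cap Y$. Its part of weight $c(\beta)$ is finitely generated over $\mathbb C[Y]^\beta=\mathbb C[T^*V^\beta]$. This part is supported on the projection of $SS(M)\cap Y$, which is $SS(M)\cap T^*V^\beta$. Now use (a). ∎

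Let $\mathcal N(G,V)$ be the intersection of $\mu^{-1}(0)$ with the nullcone of $T^*V$. Call a coherent module *nilpotent* if its characteristic variety lies in $\mathcal N(G,V)$.

**Lemma 2.3.** *The variety $\mathcal N(G,V)$ is isotropic. A nilpotent module is holonomic and contains each irreducible representation of $G$ finitely many times. For a cocharacter $\beta$ of $G$ we have $\mathcal N(G,V)\cap T^*V^\beta=\mathcal N(G_\beta,V^\beta)$, so $\operatorname{Res}_\beta$ preserves nilpotence.*

*Proof.* The variety is a finite union of sets $G\cdot((T^*V)_{\delta>0}\cap\mu^{-1}(0))$. The $G$-saturation of an isotropic subvariety of $\mu^{-1}(0)$ is isotropic. Each multiplicity space of $\operatorname{gr}M$ is a finitely generated $\mathbb C[T^*V]^G$-module supported at the origin, so it is finite-dimensional. The last claim follows from Lemma 2.2(c) and Luna's theorem [Lu] that $T^*V^\beta/\!\!/G_\beta\to T^*V/\!\!/G$ is finite. ∎

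## 3. Unstable modules are induced

Identify $\mathfrak t$ with $\mathfrak t^*$ by a rational $W$-invariant inner product. Let $\omega_j$ be the weights of $\mathsf E$, with multiplicity, and let $\rho$ be the half-sum of the positive roots. Define two bounded $W$-stable sets
$$\Sigma=\Big\{\sum a_j\omega_j:0\le a_j\le1\Big\},\qquad\Omega=\{y:\operatorname{dist}(y,\Sigma)\le|\rho|\}.$$
For $M\in\mathcal D(V/G)$, let $\Theta(M)$ be the union of the orbits $W(\eta+\rho)$, where $\eta$ runs over the highest weights occurring in $H^\bullet(M)$. Say that $M$ *avoids* $y\in\mathfrak t_{\mathbb Q}$ if $y-\Theta(M)$ does not meet $\Omega$.

**Lemma 3.1.** *Suppose $M\ne0$ avoids $y$. Then there is a cocharacter $\beta$ of $G$ with $\langle y,\beta\rangle>0$ such that the counit $\operatorname{Ind}_\beta\operatorname{Res}_\beta M\to M$ is nonzero on cohomology.*

*Proof.* Choose $\theta$ in the discrete set $\Theta(M)$ minimizing $\operatorname{dist}(y-\theta,\Sigma)$. Let $z$ be the point of $\Sigma$ nearest to $y-\theta$, and put $\beta=y-\theta-z$. Then $\beta$ is rational and $|\beta|>|\rho|$.

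The point $z=\sum a_j\omega_j$ maximizes $\langle\beta,\cdot\rangle$ on $\Sigma$. So $a_j=1$ for every weight of $\mathsf E_+$. Let $\omega$ be a weight of $\bigwedge^j\mathsf E_+$ with $j>0$. Then $z-(1-t)\omega\in\Sigma$ for $0\le t\le1$. For small $t>0$ we get
$$\operatorname{dist}(y-\theta-\omega,\Sigma)\le|\beta-t\omega|<|\beta|.$$
By minimality, $\theta+\omega\notin\Theta(M)$.

Choose a Borel subgroup $B$ with $T\subset B\subset P_\beta$, and take its roots as the positive ones. This does not change $\Theta(M)$. Kostant's theorem [Ko] says that the cohomology of the nilradical of $B$, with coefficients in the irreducible representation of highest weight $\eta$, has weights $w(\eta+\rho)-\rho$. Hence
$$\operatorname{Ext}_B^\bullet(\mathbb C_\lambda,M)\ne0\iff\lambda+\rho\in\Theta(M).$$

Take $\lambda=\theta-\rho$. The terms $M\otimes\bigwedge^j\mathsf E_+^*$ with $j>0$ are filtered by the $M\otimes\mathbb C_{-\omega}$, and $\operatorname{Ext}^\bullet_B(\mathbb C_\lambda,M\otimes\mathbb C_{-\omega})=0$. Therefore
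$$\operatorname{Ext}^\bullet_B(\mathbb C_\lambda,K_\beta M)\xrightarrow{\ \sim\ }\operatorname{Ext}_B^\bullet(\mathbb C_\lambda,M)\ne0.\tag{3.1}$$
By Lemma 2.2(b), the counit is nonzero in $D(\operatorname{Rep}B)$, hence in $D(\operatorname{Rep}G)$. Since $\operatorname{Rep}G$ is semisimple, it is nonzero on cohomology.

By (3.1), $\lambda$ is a weight of $H^\bullet K_\beta(M)$ minus a sum of distinct positive roots. Lemma 2.2(a) gives $\langle\theta,\beta\rangle\ge c(\beta)-\langle\rho,\beta\rangle$. Also $\langle z,\beta\rangle=\sum|\varphi_i(\beta)|\ge-c(\beta)$. Thus
$$\langle y,\beta\rangle=|\beta|^2+\langle z,\beta\rangle+\langle\theta,\beta\rangle\ge|\beta|^2-\langle\rho,\beta\rangle>0.\qquad∎$$

**Proposition 3.2.** *Let $\chi$ be a character of $G$. Call a cocharacter $\beta$ of $G$ positive if $\langle\chi,\beta\rangle>0$.*

- *(a) A simple $\chi$-unstable module $M$ is a quotient of $H^0\operatorname{Ind}_\beta\operatorname{Res}_\beta M$ for some positive $\beta$.*
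- *(b) If $\operatorname{Res}_\beta N=0$ for all positive $\beta$, then $\operatorname{Ext}^\bullet(M,N)=0$ for all coherent $\chi$-unstable $M$.*
- *(c) There is $k_0$ such that no coherent $\chi$-unstable module contains $\mathbb C_{k\chi}$ for $k\ge k_0$.*

*Proof.* There is a finite set of irreducible representations $\sigma$, including the trivial one, such that $M$ avoids $k\chi$ exactly when $H^\bullet(M)$ contains none of the $\sigma\otimes\mathbb C_{k\chi}$.

Let $M$ be coherent and unstable. Then $\bigoplus_{k\ge0}\operatorname{Hom}_G(\sigma\otimes\mathbb C_{k\chi},\operatorname{gr}M)$ is finitely generated over the graded ring of semi-invariants of weights $k\chi$, $k\geq 0$. It is killed by a power of the positive part of that ring, so it vanishes in large degrees. Thus $M$ avoids $k\chi$ for $k\gg0$, and Lemma 3.1 gives (a).

Now fix a positive $\beta$ and any $N$. The relative de Rham complex expresses the representation underlying $\operatorname{Ind}_\beta N$ as a finite iterated extension of shifts of
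$$R\Gamma\big(G/P_\beta,\ \textstyle\bigwedge^j(\mathfrak g/\mathfrak p_\beta)^*\otimes\operatorname{Sym}(\mathsf E_-)\otimes N\big).$$
The $\beta$-weights of the coefficients are bounded above independently of $N$, since $\beta$ acts on $H^\bullet N$ with a fixed weight. By Bott's theorem, each element of $\Theta(\operatorname{Ind}_\beta N)$ has a $W$-conjugate whose pairing with $\beta$ is at most a constant $C_\beta$. On the $W$-stable set $k\chi-\Omega$, this pairing tends uniformly to $+\infty$ with $k$.

There are only finitely many functors $\operatorname{Ind}_\beta$. Let $\mathcal U$ be the localizing subcategory generated by their images, for positive $\beta$. We conclude that there is $k_0$ such that all objects of $\mathcal U$ avoid $k\chi$ for $k\ge k_0$.

Let $M$ be coherent and unstable. Bousfield localization gives a triangle $M_1\to M\to M_2$ with $M_1\in\mathcal U$ and $\operatorname{Res}_\beta M_2=0$ for all positive $\beta$. The object $M_2$ avoids $k\chi$ for $k\gg0$, so $M_2=0$ by Lemma 3.1. Hence $M\in\mathcal U$, which proves (b) and (c). ∎

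Combining (a) with Lemma 2.1 and (2.1) gives the following.

**Corollary 3.3.** *A $\chi$-unstable simple summand of $L_\gamma$ is a summand of $L_{w\gamma+n\beta}$ for some $w\in W$, some cocharacter $\beta$ of $G$ with $\langle\chi,\beta\rangle>0$, and all $n\gg0$.*

## 4. Proof of Theorem 1

Call a bounded complex $M$ of $D$-modules *null* if $K_\gamma(M)$ is acyclic for every generic cocharacter $\gamma$ of $Q$. This definition does not use equivariance.

If $M$ is equivariant for $G$, $\tilde G$ or $Q$, it is null if and only if $\operatorname{Ext}^\bullet(L_\gamma,M)=0$ for all generic $\gamma$. Indeed, this Ext is the equivariant cohomology of the complex $\operatorname{Res}_\gamma M$ on a point. For a connected group, the lowest cohomology group of such a complex survives in its equivariant cohomology.

In the next two statements, $Q$ may be any connected reductive group acting on $V$.

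**Lemma 4.1.** *Let $M$ be a simple nilpotent $Q$-equivariant module and $\chi\ne0$ a character of $Q$. If $M$ is neither $\chi$-unstable nor $(-\chi)$-unstable, then $M$ is null.*

*Proof.* Choose semi-invariants $f_\pm\in\mathbb C[T^*V]$ of weights $\pm a\chi$, $a>0$, which are homogeneous along the fibers and do not vanish identically on $SS(M)$. Let $\mathcal S_\pm\subset D$ be the multiplicative set of semi-invariant operators whose principal symbol is a power of $f_\pm$. By reductivity, every power occurs.

We check that $\mathcal S_\pm$ is a left Ore set. Let $s\in\mathcal S_\pm$, and let $U\subset D$ be a finite-dimensional subrepresentation. The left ideal $J=\{x:xU\subset Ds\}$ is $Q$-stable, and $D/J$ embeds in a finite sum of copies of $D/Ds$. So $\operatorname{gr}J$ contains a power of $f_\pm$. By reductivity this lifts to an element of $J\cap\mathcal S_\pm$, which is the Ore condition.

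The $\mathcal S_\pm$-torsion of $M$ is therefore a submodule. It is not all of $M$, since $f_\pm$ does not vanish on $SS(M)$. So every element of $\mathcal S_\pm$ acts injectively on $M$.

Let $m(\sigma)<\infty$ be the multiplicity in $M$ of an irreducible representation $\sigma$. Injectivity gives
$$m(\sigma)\le m(\sigma\otimes\mathbb C_{a\chi})\le m(\sigma).$$
Hence every element of $\mathcal S_\pm$ acts bijectively, and $M$ is a module over $\mathcal S_\pm^{-1}D$.

Let $\gamma$ be generic. Perturbing it, we may assume $\langle\chi,\gamma\rangle\ne0$, and by symmetry $\langle\chi,\gamma\rangle>0$. An element of $\mathcal S_+$ with symbol $f_+$ has positive $\gamma$-weight, so it lies in $D\mathsf E_+$. Thus $\mathcal S_+^{-1}(D/D\mathsf E_+)=0$. By flatness of Ore localization,
$$K_\gamma(M)=\operatorname{RHom}_D(D/D\mathsf E_+,M)=\operatorname{RHom}_{\mathcal S_+^{-1}D}(0,M)=0.\qquad∎$$

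We will use Mochizuki's decomposition theorem [Mo]: the direct image of a semisimple algebraic holonomic D-module under a projective morphism of smooth varieties is a sum of shifts of simple holonomic D-modules.

**Proposition 4.2.** *Suppose a central cocharacter of $Q$ acts on $V$ by scalars with positive weight. Then every simple nilpotent $Q$-equivariant module $M$ is null or is a summand of some $L_\gamma$.*

*Proof.* We induct on $\dim V$. The case $V=0$ is clear. Otherwise $\chi=\det V$ is nonzero.

By Lemma 4.1 we may assume that $M$ is unstable for $\chi$ or $-\chi$. Proposition 3.2(a) gives $\beta$ with $\langle\chi,\beta\rangle\ne0$, so $V^\beta\ne V$. Moreover $M$ is a composition factor of $H^\bullet\operatorname{Ind}_\beta M'$, for some composition factor $M'$ of $H^\bullet\operatorname{Res}_\beta M$. By Lemma 2.3, $M'$ is nilpotent, so the inductive hypothesis applies to it.

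If $M'$ is a summand of $L'_\gamma$, then $M$ is a summand of $L_{\gamma+n\beta}$.

If $M'$ is null, then Lemma 2.1 gives
$$\operatorname{Ext}^\bullet(L_\gamma,\operatorname{Ind}_\beta M')=\operatorname{Ext}^\bullet(\operatorname{Res}_\beta^*L_\gamma,M')=0,$$
so $\operatorname{Ind}_\beta M'$ is null. This complex is, up to shift, the direct image of a simple holonomic module on $Q/P_\beta\times V$. By Mochizuki's theorem $M$ is a summand of it, so $M$ is null. ∎

We return to $Q=G\times\mathbb C^*\times\mathbb C^*$. The next lemma uses the path basis of [W, §2.3], whose construction we recall in the proof.

**Lemma 4.3.** *Suppose a simple module $M$ is a summand of both $L_{\gamma_+}$ and $L_{\gamma_-}$, where $\pm\langle\varepsilon,\gamma_\pm\rangle>0$. Then $M$ is a summand of some $L_\gamma$ with $\langle\varepsilon,\gamma\rangle=0$.*

*Proof.* Let $\gamma_w$ be the point where the segment $[\gamma_+,w\gamma_-]$ meets $\ker\varepsilon$. Since $\Gamma_\psi\ne\emptyset$, no weight or root vanishes identically on $\ker\varepsilon$. Perturbing $\gamma_\pm$ does not change the simple summands of $L_{\gamma_\pm}$. So we may assume that no weight or root vanishes at $\gamma_\pm$ or at any $\gamma_w$.

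The space $\operatorname{Ext}^\bullet(L_{\gamma_-},L_{\gamma_+})$ is the equivariant Borel–Moore homology of a fiber product, and composition is convolution [CG, §8.6]. The fiber product is stratified by the cells $C(\gamma_+,w\gamma_-)$, where
$$C(a,c)=G\times^{P_a\cap P_c}(V_{a>0}\cap V_{c>0}).$$
The homology of each cell is generated over $H^\bullet(BT)$ by its fundamental class.

If $b$ lies on the segment $[a,c]$, then
$$V_{a>0}\cap V_{c>0}\subset V_{b>0}\subset V_{a>0}+V_{c>0},$$
and the same inclusions hold for the Borel subalgebras. Thus the lengths of the relative positions add. Over $C(a,c)$, the intersection defining the convolution $[\overline{C(a,b)}]*[\overline{C(b,c)}]$ is transverse and maps isomorphically onto $C(a,c)$. So this convolution equals $[\overline{C(a,c)}]$ plus classes supported on lower cells.

Consequently every element of $\operatorname{Ext}^\bullet(L_{\gamma_-},L_{\gamma_+})$ is a sum of morphisms that factor through shifts of the $L_{\gamma_w}$. The same is then true of $\operatorname{id}_M$. Since $\operatorname{End}M=\mathbb C$, the module $M$ is a summand of some $L_{\gamma_w}$. ∎

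*Proof of Theorem 1.* Let $M\in p\mathcal O$ be simple and not null. Let $e$ be the vector field of the factor $\mathbb C^*\subset\tilde G$. Since $M$ is simple and $e$ acts locally finitely, $e$ is diagonalizable on $M$ with eigenvalues in one coset $c+\mathbb Z$.

The same holds for the modules $H^j(M_+)$, which are computed by a Čech complex of localizations of $M$. For generic $\gamma$ these modules are sums of copies of $D/D\mathsf E_+$, on which $e$ has integer eigenvalues. As $M$ is not null, $c\in\mathbb Z$. So $M$ is $\tilde G$-equivariant.

The set $\mathcal N_\psi$ lies in the nullcone for $\tilde G$, so $M$ has finite $\tilde G$-multiplicities. The Euler vector field commutes with $\tilde G$ and therefore acts locally finitely. Repeating the previous argument shows that $M$ is $Q$-equivariant. By Proposition 4.2, $M$ is a summand of some $L_\gamma$.

A $Q$-semi-invariant of weight $\pm k\varepsilon$, $k>0$, is a $\tilde G$-invariant vanishing at $0$. So $M$ is unstable for both $\varepsilon$ and $-\varepsilon$. By Corollary 3.3 for $Q$ and Lemma 4.3, we can take $\gamma$ to be a cocharacter of $\tilde G$.

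The set $\mathcal N_\psi$ is $\nu$-unstable for $\tilde G$. By Corollary 3.3 for $\tilde G$, we can also arrange $\langle\nu,\gamma\rangle>0$. After rescaling, $\gamma\in\Gamma_\psi$. This proves (a) for every simple that is not null. Conversely, a module of type (a) is not null.

Verdier duality preserves characteristic varieties and twisted $\mathbb C^*$-equivariance, so it permutes the simples of $p\mathcal O$. It preserves those of type (a), hence also the null ones. So a null simple satisfies both vanishings in (b). The final assertion is Corollary 3.3 for $G$ and $\xi$. ∎

The extra component of the moment map for $\tilde G$ is an invariant vanishing at $0$. Hence $\mathcal N_\psi\cap\mu^{-1}(0)\subset\mathcal N(\tilde G,V)$, and objects of $p\mathcal O$ have finite length. Theorem 1 therefore splits $p\mathcal O$, and with it $\mathcal O_H$, into two direct factors.

## 5. Proof of Theorem 2

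A *family* is a $W$-stable set $\Gamma$ of generic cocharacters such that $\gamma+n\beta\in\Gamma$ for all $\gamma\in\Gamma$, all integral cocharacters $\beta$ of $T$, and all $n\gg0$. Examples are $\Gamma_\phi$, $\Gamma_\psi$ and the set of all generic cocharacters. Below, $n$ is always large and sufficiently divisible.

Fix a family. Let $L$ be the sum of the finitely many distinct $L_\gamma$, $\gamma\in\Gamma$, and put $A=\operatorname{Ext}^\bullet(L,L)$. Let $\mathcal T$ be the thick subcategory generated by $L$, and $\mathcal T_u$ the one generated by the unsteady $L_\gamma$. Let $I\subset A$ be the ideal generated by the identities of the unsteady $L_\gamma$.

The following is a geometric form of the stratification in [W, §2.6], proved by the method of Atiyah and Bott [AB]. In it $\xi$ may be a rational character.

**Proposition 5.1.** *The quotient functor $\mathcal T\to\mathcal T/\mathcal T_u$ has a right adjoint, and $\operatorname{Ext}^\bullet_{\mathcal T/\mathcal T_u}(L,L)=A/I$.*

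*Proof.* Let $b(\gamma)$ be the point of the cone $R_\gamma$ nearest to $\xi$. It is rational, is nonzero exactly when $\gamma$ is unsteady, and satisfies
$$\langle\xi,b\rangle=|b|^2,\qquad|\xi-b|^2=|\xi|^2-|b|^2.$$
List the nonzero values of $b$ on $\Gamma$, up to $W$, as $\beta_1,\dots,\beta_m$ with non-increasing norms. Let $\mathcal T_j$ be generated by the $L_\gamma$ with $b(\gamma)\in W\beta_i$ for some $i\le j$.

We induct on $\dim G+\dim V$. If some $\beta_j$ is central and acts trivially on $V$, then every $\gamma$ is unsteady and there is nothing to prove. Otherwise fix $j$ and put $\beta=\beta_j$. The proposition holds for $(G_\beta,V^\beta)$ with the family $\Gamma$ and the character $\xi-\beta$. Write $\mathcal T'_u\subset\mathcal T'$ for the corresponding categories.

*Step 1: induction.* Suppose $\delta\in R'_\gamma$ and $\langle\xi-\beta,\delta\rangle>0$. For small $t>0$, the point $\beta+t\delta$ lies in $R_{\gamma+n\beta}$ and is closer to $\xi$ than $\beta$ is. So $|b(\gamma+n\beta)|>|\beta|$. This shows $\operatorname{Ind}_\beta\mathcal T'_u\subset\mathcal T_{j-1}$.

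For arbitrary $\gamma$ we have $\beta\in R_{\gamma+n\beta}$, so $b(\gamma+n\beta)$ equals $\beta$ or has larger norm. If $b(\gamma)=\beta$, then $L_\gamma$ is a summand of $\operatorname{Ind}_\beta L'_\gamma$. Thus $\mathcal T_j$ is generated by $\mathcal T_{j-1}$ and $\operatorname{Ind}_\beta\mathcal T'$.

*Step 2: restriction.* Suppose $b\in R_\gamma$ satisfies $\langle\xi,b\rangle=|b|^2\ge|\beta|^2$, and $wb\ne\beta$. Then $wb\in R'_{w\gamma}$ and
$$\langle\xi-\beta,wb\rangle=|b|^2-\langle\beta,wb\rangle>0,$$
so $L'_{w\gamma}\in\mathcal T'_u$. By Lemma 2.1, both restriction functors send $\mathcal T_{j-1}$ into $\mathcal T'_u$. Hence
$$\operatorname{Ind}_\beta:\mathcal T'/\mathcal T'_u\to\mathcal T/\mathcal T_{j-1}$$
is well defined and retains both adjoints.

Apply the same inequality to $\gamma+n\beta$, with $b=\beta$. All Mackey terms of $\operatorname{Res}_\beta\operatorname{Ind}_\beta L'_\gamma$ then lie in $\mathcal T'_u$, except that of the identity double coset. The unit of adjunction identifies $L'_\gamma$ with that term. So the displayed functor is fully faithful.

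It follows that $\mathcal T/\mathcal T_{j-1}\to\mathcal T/\mathcal T_j$ has a right adjoint, given by the cone of the counit. For $L$ we obtain a triangle
$$\operatorname{Ind}_\beta\operatorname{Res}_\beta L\to L\to N\xrightarrow{\ \partial\ },\qquad\operatorname{Res}_\beta N\in\mathcal T'_u,\tag{5.1}$$
and $\operatorname{Ext}^\bullet_{\mathcal T/\mathcal T_j}(L,L)=\operatorname{Ext}^\bullet_{\mathcal T/\mathcal T_{j-1}}(L,N)$.

*Step 3: the connecting map vanishes.* Let $\mathrm{eu}\in H^\bullet(BG_\beta)$ be the Euler class of $V/V^\beta$. Consider the inclusions $s:V^\beta\to V_{\beta\ge0}$ and $i:V_{\beta\ge0}\to V$. By the contraction principle, $\operatorname{Res}_\beta N=s^*i^!N$ and $\operatorname{Res}_\beta^*N=s^!i^*N$, up to shift.

For the zero section $z$ of an equivariant vector bundle, the Euler class kills the cone of $z^!\to z^*$. So after inverting $\mathrm{eu}$,
$$s^*i^!N\cong(is)^!N\cong(is)^*N\cong s^!i^*N.$$
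Thus a power of $\mathrm{eu}$, acting on $\operatorname{Res}^*_\beta N$, factors through a shift of $\operatorname{Res}_\beta N$. It is therefore zero in $\mathcal T'/\mathcal T'_u$.

On the other hand, $\mathrm{eu}$ is not a zero divisor on $A'/I'$. Indeed $\beta$ is central in $G_\beta$ and acts trivially on $V^\beta$. So $A'=A''\otimes\mathbb C[u]$, where $u$ is the equivariant parameter of $\beta$, and $I'$ is generated by idempotents of $A''$. The class $\mathrm{eu}$ is a polynomial in $u$ whose leading coefficient is a nonzero scalar.

By adjunction and Lemma 2.1, the connecting map of (5.1) takes values in
$$\operatorname{Ext}^\bullet_{\mathcal T'/\mathcal T'_u}(\operatorname{Res}_\beta^*L,\operatorname{Res}_\beta L),$$
which has no $\mathrm{eu}$-torsion. Its values factor through $\operatorname{Res}^*_\beta N$, so they are torsion, hence zero.

Thus $\operatorname{Ext}^\bullet(L,L)$ in $\mathcal T/\mathcal T_{j-1}$ surjects onto the same algebra in $\mathcal T/\mathcal T_j$. The kernel consists of the maps factoring through $\operatorname{Ind}_\beta\operatorname{Res}_\beta L$, which is a sum of shifts of unsteady $L_\gamma$. Taking $j=1,\dots,m$ in turn proves the proposition. ∎

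**Corollary 5.2.** *We have $\operatorname{Ext}_{\mathcal H}^\bullet(L,L)=A/I$. If $M$ is a simple of type (b), then $\operatorname{Ext}^\bullet_{\mathcal H}(M,L_\gamma)=0$ for every generic $\gamma$.*

*Proof.* Proposition 5.1 gives a map $L\to N$ with cone in $\mathcal T_u$, where $N\in\mathcal T$ is right orthogonal to $\mathcal T_u$. This map is an isomorphism in $\mathcal H$.

Suppose $\langle\xi,\beta\rangle>0$. Every $\operatorname{Ind}_\beta L'_\gamma$ is unsteady, so $\operatorname{Res}_\beta N$ is right orthogonal to all the $L'_\gamma$. By Lemma 2.1 it lies in the thick subcategory they generate, so it vanishes.

By Proposition 3.2(b), $N$ is right orthogonal to all unstable modules. Hence $\operatorname{Ext}^\bullet_{\mathcal H}(-,L)=\operatorname{Ext}^\bullet(-,N)$. This gives the first claim. For the second, take the family of all generic cocharacters and use Theorem 1(b). ∎

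*Proof of Theorem 2.* Take $\Gamma=\Gamma_\phi$. We use two results of Webster, neither of which depends on $(\dagger)$ or $(\dagger')$.

1. The dg algebra $\operatorname{REnd}(L)$ is formal [W, §2.8].
2. Integral weight modules over the Coulomb branch are equivalent to finite-dimensional $A$-modules on which $H^{>0}(BG)$ acts nilpotently. The weight space at $\gamma$ vanishes exactly when $\operatorname{id}_{L_\gamma}$ acts by zero [W, §§2.7, 4.1].

Webster uses Borel subgroups in place of the $P_\gamma$, which gives a Morita equivalent algebra. Verdier duality identifies $A$ with its opposite.

If $\xi$ is bounded above on the weights of a module, then $I$ kills it. Indeed, an unsteady $L_\gamma$ is a summand of $L_{\gamma+n\beta}$ with $\langle\xi,\beta\rangle>0$ and $n$ arbitrarily large. Conversely, the arrangement of weight and root hyperplanes in $\psi+\mathfrak t_{\mathbb R}$ has finitely many faces. If $\xi$ is unbounded above on a face, then its points are unsteady. So $\mathcal O_C$ consists exactly of the modules killed by $I$.

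Let $S$ be the sum of the distinct simple summands of $L$ that are nonzero in $\mathcal H$, and put $A_\xi=\operatorname{Ext}_{\mathcal H}^\bullet(S,S)$. This algebra is non-negatively graded, with semisimple degree-zero part. By Corollary 5.2 it is graded Morita equivalent to $A/I$. So $\mathcal O_C$ is the category of finite-dimensional nilpotent $A_\xi$-modules.

By formality, $\mathcal T$ is the category of perfect dg $A$-modules. Let $N$ be as in the proof of Corollary 5.2. The dg module $A/I$ is right orthogonal to $\mathcal T_u$, so $A\to A/I$ factors through $N$. The resulting map $N\to A/I$ is a quasi-isomorphism by Proposition 5.1. Multiplication then gives a quasi-isomorphism of dg algebras
$$A/I\to\operatorname{REnd}_A(A/I)\simeq\operatorname{REnd}_{\mathcal H}(L).$$
Hence $\operatorname{REnd}_{\mathcal H}(S)$ is formal too.

Iterated extensions of summands of $S$ are therefore described by twisted complexes over $A_\xi$. Such a complex is a finite-dimensional $(A_\xi)_0$-module $U$ with a strictly triangular map
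$$\delta:U\to(A_\xi)_1\otimes_{(A_\xi)_0}U$$
whose square vanishes in $(A_\xi)_2\otimes_{(A_\xi)_0} U$. This is exactly a nilpotent module over the quadratic dual $A_\xi^!$. Morphisms are the maps commuting with $\delta$, and there are no homotopies because $A_\xi$ has no negative part.

This identifies $\mathcal O_C^!$ with the Serre subcategory generated by $S$. Graded $U$ correspond to linear complexes of projective $A_\xi$-modules, which is the graded lift of [W, §2.12].

Finally, the simple summands of $L_\gamma$ depend only on the subspace $V_{\gamma>0}$, since $P_\gamma$ lies in its stabilizer. So for saturated $\phi$, the families $\Gamma_\phi$ and $\Gamma_\psi$ give the same simples. ∎

**Remark 5.3.** Webster also requires the eigenspaces of $\xi$ to be finite-dimensional. This is automatic when all semistable points of $\mu^{-1}(0)$ are stable. Suppose $\xi$ has an unbounded level set on the face containing $\gamma$. Then $R_\gamma$ contains some $\beta\ne0$ with $\langle\xi,\beta\rangle=0$, so $SS(L_\gamma)$ contains no stable point. Thus $L_\gamma$ is unstable, and $\operatorname{id}_{L_\gamma}\in I$ by Corollary 5.2.

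## 6. Proof of Theorem 3

We show that the characteristic cycle of a simple of type (b) lies in the kernel of a nondegenerate intersection pairing.

### 6.1 Lagrangian cycles

This subsection applies to any pair $(G,V)$. Let $\mathcal Z(G,V)$ be the $\mathbb Q$-span of the components of $\mathcal N(G,V)$ of dimension $\dim V$.

For a cocharacter $\beta$ of $G$, put $Y=(T^*V)_{\beta\ge0}$ and let $\operatorname{pr}:Y\to T^*V^\beta$ be the projection. For a component $\Lambda'\in\mathcal Z(G_\beta,V^\beta)$, the moment map defines
$$G\times^{P_\beta}\operatorname{pr}^{-1}(\Lambda')\to T^*(G/P_\beta).$$
Take the refined preimage of the zero section and push it forward to $T^*V$. This defines a linear map $\operatorname{Ind}_\beta:\mathcal Z(G_\beta,V^\beta)\to\mathcal Z(G,V)$. The formula for the characteristic cycle of a proper direct image [KS, §9.4] says that
$$CC(\operatorname{Ind}_\beta L'_\gamma)=\pm\operatorname{Ind}_\beta CC(L'_\gamma).$$

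**Lemma 6.1.**

- *(a) A $\chi$-unstable component $\Lambda\in\mathcal Z(G,V)$ lies in the sum of the images of the $\operatorname{Ind}_\beta$ with $\langle\chi,\beta\rangle>0$.*
- *(b) If a central cocharacter of $G$ acts by scalars with positive weight, then $\mathcal Z(G,V)$ is spanned by the $CC(L_\gamma)$, for generic cocharacters $\gamma$ of $G$.*

*Proof.* (a) We use the Kempf–Hesselink stratification [Ho]. The unstable locus is a finite disjoint union of strata $G\times^{P_\beta}Y^\circ$ with $\langle\chi,\beta\rangle>0$. Here $Y^\circ=\operatorname{pr}^{-1}(U)$ for an open set $U\subset T^*V^\beta$, and $Y\setminus Y^\circ$ lies in strictly higher strata.

Take the stratum containing the generic point of $\Lambda$. Put $r=\dim V$, $r'=\dim V^\beta$ and $u=\dim G/P_\beta$. Then $\Lambda\cap Y^\circ$ is irreducible of dimension $r-u$. Let $\Lambda'$ be the closure of its projection to $T^*V^\beta$. It lies in $\mathcal N(G_\beta,V^\beta)$, so $\dim\Lambda'\le r'$.

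For $z\in U\cap\mu^{-1}(0)$, consider $\mu:\operatorname{pr}^{-1}(z)\to(\mathfrak g/\mathfrak p_\beta)^*$. Its differential at $z$ is dual to the map $\mathfrak g_{\beta<0}\to(T^*V)_{\beta<0}$, $a\mapsto az$. That map is injective, because the stabilizer of $z$ lies in $P_\beta$.

Since $\beta$ contracts $\operatorname{pr}^{-1}(z)$ to $z$, the map $\mu$ is a submersion on all of $\operatorname{pr}^{-1}(z)$. Its zero fiber is smooth and connected, of dimension $r-r'-u$.

Thus $\operatorname{pr}^{-1}(\Lambda'\cap U)\cap\mu^{-1}(0)$ is irreducible of dimension $\dim\Lambda'+r-r'-u$. It contains $\Lambda\cap Y^\circ$. So $\dim\Lambda'=r'$ and the two varieties coincide. Hence $\operatorname{Ind}_\beta\Lambda'$ is $\Lambda$ plus components lying in higher strata. Descending induction on the stratum proves (a).

(b) Induct on $\dim V$, the case $V=0$ being clear. For $V\ne0$ let $\chi=\det V$. A product of semi-invariants of weights $a\chi$ and $-a\chi$, $a>0$, vanishes on the nullcone. So each irreducible component is unstable for $\chi$ or for $-\chi$. Apply (a), the inductive hypothesis and (2.1). ∎

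### 6.2 The intersection pairing

Assume that $G$ acts freely on $\mu^{-1}(0)^{ss}\ne\emptyset$. Then $X=\mu^{-1}(0)^{ss}/G$ is smooth and symplectic of dimension $2d$, where $d=\dim V-\dim G$. It is projective over the cone $X_0=\mu^{-1}(0)/\!\!/G$. Let $C\subset X$ be the fiber over $0$, and let $X^\pm$ be the image of $\mathcal N_{\pm\psi}\cap\mu^{-1}(0)^{ss}$. The intersection $X^+\cap X^-=C$ is compact.

**Lemma 6.2.** *For each nonzero $d$-cycle $Z$ on $X^+$ there is a $d$-cycle $Z'$ on $X^-$ with $Z\cdot Z'\ne0$.*

*Proof.* We first show that each component $F$ of the fixed locus $X^\psi$ is a symplectic resolution of $\operatorname{Spec}\mathbb C[F]$.

Let $\mathcal X\to\mathcal X_0$ be the GIT and affine quotients of $\{(x,c):\mu(x)=c\xi\}$. Freeness is an open condition, and scaling moves every point of $\mathcal X$ towards $X$. So the action is free on the whole semistable locus, and $c:\mathcal X\to\mathbb A^1$ is smooth.

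Suppose $\mu(x)=c\xi$ with $c\ne0$, and $x$ has a limit $x_0$ under $\beta$. Then $c\langle\xi,\beta\rangle=\langle\mu(x_0),\beta\rangle=0$. So all such $x$ are semistable, and $\mathcal X\to\mathcal X_0$ is an isomorphism over $c\neq0$.

The component $\mathcal F$ of $\mathcal X^\psi$ containing $F$ is smooth over $\mathbb A^1$, with symplectic fibers. So it has trivial canonical bundle, and it is projective and birational over its image in $\mathcal X_0$. Grauert–Riemenschneider vanishing gives $H^{>0}(\mathcal F,\mathcal O)=0$, hence $H^{>0}(F,\mathcal O)=0$.

A general fiber of $F\to\operatorname{Spec}\mathbb C[F]$ is smooth, connected and projective with trivial canonical bundle. The top cohomology of its structure sheaf is nonzero, so it must be a point. This proves the claim.

Symplectic resolutions are semismall [Ka]. For a projective semismall map from a smooth variety $F$, the intersection form on the components of a fiber of dimension $\frac12\dim F$ is nondegenerate [dCM]. We apply this to the fiber $F\cap C$.

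Let $F^\pm\to F$ be the attracting and repelling Białynicki-Birula bundles. They have rank $d-\frac12\dim F$ and meet transversally along $F$. We have $X^\pm=\bigsqcup_FF^\pm|_{F\cap C}$. Hence
$$Z=\sum_F\overline{F^+|_{Z_F}}$$
for middle-dimensional cycles $Z_F$ of $F$ supported on $F\cap C$.

Let $h(F)$ be the weight of $\psi$ on an equivariant ample line bundle along $F$, signed so that it increases along orbits from $t=0$ to $t=\infty$. The boundary of $F^+$ lies in attracting bundles with larger $h$. The boundary of $F^-$ lies in repelling bundles with smaller $h$.

Choose $F$ with $Z_F\ne0$ and $h(F)$ minimal. Choose $Z'_F$ on $F\cap C$ with $Z_F\cdot Z'_F\ne0$, and put $Z'=\overline{F^-|_{Z'_F}}$. By the ordering, the supports of $Z$ and $Z'$ meet only in $F$, and the other terms of $Z$ do not meet $F$. Transversality gives $Z\cdot Z'=Z_F\cdot Z'_F\ne0$. ∎

For a coherent module $N$ with a $G$-stable good filtration, $\operatorname{gr}N$ descends to a coherent sheaf $\bar N$ on $X$. If $N$ is holonomic, write $CC_X(N)$ for the $d$-cycle of $\bar N$.

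**Lemma 6.3.** *Let $M,N$ be holonomic modules whose supports in $X$ have compact intersection. If $\operatorname{Ext}_{\mathcal H}^\bullet(M,N)=0$, then $CC_X(M)\cdot CC_X(N)=0$.*

*Proof.* Write $N_k=\operatorname{Hom}_G(\mathbb C_{k\xi},N)$. On $\mathcal D(V/G)$ this functor is corepresented by an object with underlying complex $D\otimes^L_{U\mathfrak g}\mathbb C_{k\xi}$. Its associated graded is the Koszul complex of $\mu$, and $\mu$ is a submersion along $\mu^{-1}(0)^{ss}$. So in $\mathcal H$ this object is isomorphic to its zeroth cohomology $D_k$, and $\bar D_k=\mathcal O_X(-k)$.

By Proposition 3.2(c) and Serre's theorems, for all large $k$ we have
$$\operatorname{RHom}_{\mathcal H}(D_k,N)=N_k,\qquad R\Gamma(X,\bar N(k))=(\operatorname{gr}N)_k.\tag{6.1}$$

We construct a filtered complex $M^\bullet\to M$, in degrees $\le0$, such that $\bar M^\bullet\to\bar M$ is a resolution. Its terms will be finite sums of filtered shifts of modules $D_k$ satisfying (6.1).

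To start, lift generating sections of $\bar M(k)$ to $M_k$. The resulting map $M^0\to M$ is a strict surjection on the spaces $(-)_l$ for $l\gg0$. So its kernel, with the induced filtration, has associated sheaf $\ker(\bar M^0\to\bar M)$. Now repeat with the kernel.

The complex $M^\bullet$ is also a resolution of $M$ in the heart of $\mathcal H$. By (6.1), $\operatorname{Hom}(M^\bullet,N)$ computes $\operatorname{Ext}_{\mathcal H}^\bullet(M,N)=0$. Its associated graded computes $\operatorname{Ext}_X^\bullet(\bar M,\bar N)$, which has finite total dimension.

The filtration of each term is exhaustive and bounded below, so the spectral sequence converges. Hence $\chi(\bar M,\bar N)=0$. By Riemann–Roch with supports, $\chi(\bar M,\bar N)=(-1)^dCC_X(M)\cdot CC_X(N)$. ∎

### 6.3 Conclusion

*Proof of Theorem 3(i).* Suppose $M$ is a simple of type (b) that is not unstable. Then $Z=CC_X(M)$ is a nonzero cycle on $X^+$. By Lemma 6.2 there is an irreducible $d$-dimensional subvariety $Z'\subset X^-$ with $Z\cdot Z'\ne0$.

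The closure $\Lambda$ of the preimage of $Z'$ in $T^*V$ belongs to $\mathcal Z(\tilde G,V)$ and is $(-\nu)$-unstable. Apply Lemma 6.1(a) to $\tilde G$. Then apply Lemma 6.1(b), using the inclusion $\mathcal Z(\tilde G_\beta,V^\beta)\subset\mathcal Z(Q_\beta,V^\beta)$. This expresses $\Lambda$ as a linear combination of cycles $CC(L_\gamma)$, where each $L_\gamma$ is induced along a cocharacter $\beta$ of $\tilde G$ with $\langle\nu,\beta\rangle<0$.

By (2.1), the $G$-invariants of negative $\psi$-weight vanish on $SS(L_\gamma)$. The nonconstant homogeneous $G$-invariants of non-negative weight vanish on $SS(M)$. So the supports of $M$ and $L_\gamma$ in $X$ meet inside the compact set $C$.

By Corollary 5.2 and Lemma 6.3, $Z\cdot CC_X(N)=0$ for every simple summand $N$ of these $L_\gamma$. Hence $Z\cdot Z'=0$, a contradiction. ∎

*Proof of Theorem 3(ii).* We may take $G=\prod GL_{v_i}$, since modules for its quotient by trivially acting scalars can be pulled back. Add a framing:
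$$V^+=V\oplus V'',\qquad V''=\bigoplus_i\operatorname{Hom}(\mathbb C^{v_i},\mathbb C^{v_i}),$$
with $G$ acting on the targets. Put $\xi^+=\prod\det^{-1}$. A point of $T^*V^+$ is $\xi^+$-semistable exactly when the images of the framing maps generate $\bigoplus\mathbb C^{v_i}$ under the arrows of the doubled quiver. So $G$ acts freely on the semistable locus.

Let $M\in p\mathcal O$ be simple, and put $M^+=M\boxtimes\mathcal O_{V''}$. This module is simple, with characteristic variety $SS(M)\times V''$. It is not $\xi^+$-unstable.

Extend $\psi$ to $\psi^+$ by a large positive weight on $V''$. Choose finitely many multihomogeneous generators of $\mathbb C[T^*V\times V'']^G$. Those involving $V''$ then have negative $\psi^+$-weight. The others have negative weight or vanish on $SS(M)$. So $M^+$ lies in $p\mathcal O$ for $(V^+,\psi^+)$.

By part (i), $M^+$ is not null. Since $K_\gamma(M^+)=K_\gamma(M)\otimes K_\gamma(\mathcal O_{V''})$, the module $M$ is not null either. So $M$ is of type (a). ∎
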